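\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\fB}{\mathfrak B}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\newtheorem*{main}{Theorem 4.4}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{remarks}[lemma]{Remarks}

\begin{document}

\title[Zero-cycles on fibrations]{On the fibration method for zero-cycles over an arbitrary base}
\author{Claude}
\date{Autonomous unpublished manuscript}

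\begin{abstract}
Let $f\colon X\to Y$ be a rationally connected fibration of smooth projective varieties over a number field, whose general fibers satisfy the local-global conjecture for zero-cycles. Harpaz and Wittenberg showed that the conjecture passes from $Y$ to $X$ when $Y$ is a curve, a projective space or a product of the two. We treat an arbitrary base $Y$, for the approximation form of the conjecture. The failure of ascent is finite and is bounded by an explicit subgroup of $H^3(Y,\Q/\Z(1))$. This subgroup vanishes, whatever $Y$ is, for products, Severi--Brauer schemes, quadric bundles with mild degenerations and conic bundles with irreducible discriminant. No Tate--Shafarevich group is assumed to be finite.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field and let $V$ be a smooth, projective and geometrically integral $k$-variety. Write $\cA(V)$ for the product of the Chow groups $\CH_0(V_{k_v})$ over all places $v$, the archimedean factors being taken modulo norms from $\overline{k}_v$. For an abelian group $M$, set $\widehat M=\varprojlim_m M/m$. The Brauer--Manin pairing gives a complex
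\[
\widehat{\CH_0(V)}\to\widehat{\cA(V)}\to\operatorname{Hom}(\Br V,\Q/\Z).
\]
One says that $V$ satisfies (E) if this complex is exact. Colliot-Th\'el\`ene, Sansuc, Kato and Saito conjectured that it always is \cite{CTS,KS,CT1}.

Let $\cE(V)$ be the kernel of the second map, divided by the subgroup of those elements whose image in $\cA(V)/m$ comes from $\CH_0(V)$ for every $m$. We say that $V$ satisfies $(\mathrm E')$ if $\cE(V)=0$. Thus $(\mathrm E')$ asserts that an adelic class orthogonal to the Brauer group can be approximated by a global zero-cycle, modulo any integer and at all places at once. It follows from (E). It implies that the Brauer--Manin obstruction is the only obstruction to the existence of a zero-cycle of degree one.

The fibration problem asks whether these properties pass from the base and the fibers of a morphism $f\colon X\to Y$ to its total space. Its study for zero-cycles goes back to Salberger \cite{Sa}, and curves of positive genus were allowed as bases in \cite{CT2} and \cite{W}, among other papers. For rationally connected fibers, Harpaz and Wittenberg \cite{HW1} solved the problem when $Y$ is birational to a curve, to a projective space or to a product of the two. Liang has treated certain fibrations over rationally connected bases \cite{L1}, and products of rationally connected varieties, K3 surfaces, Kummer varieties and one curve \cite{L2}.

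In this paper $Y$ is arbitrary. Throughout, $f\colon X\to Y$ is a dominant morphism of smooth, projective and geometrically integral $k$-varieties, with $\dim Y\geq1$ and with rationally connected geometric generic fiber. We assume the following.
\begin{enumerate}
\item[(F)] There is a dense open set $U\subset Y$ such that, for every finite extension $k'/k$, the fibers of $f$ over the points of $U(k')$ satisfy (E).
\end{enumerate}
By \cite{HW2}, Th\'eor\`eme A, this holds if those fibers are birational to homogeneous spaces of connected linear groups.

Put $\Lambda=\Q/\Z(1)$. A class $\theta\in H^3(Y,\Lambda)$ extends to a smooth projective model of $Y$ over a ring of $S$-integers. Hence, for almost all $v$ and every curve $\Gamma$ in the reduction of $Y$ at $v$, restriction to $\Gamma$ and the trace map give a number $\theta\cdot\Gamma\in\Q/\Z$. Call an open subset $Y^\circ\subset Y$ \emph{big} if its complement has codimension at least two. Define
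\begin{align*}
D(Y)&=\{\theta\in H^3(Y,\Lambda)\colon \theta\cdot\Gamma=0\text{ for almost all $v$ and all $\Gamma$}\},\\
D(f)&=\{\theta\in D(Y)\colon \theta\text{ vanishes on $f^{-1}(Y^\circ)$ for some big }Y^\circ\}.
\end{align*}
Our main result is the following.

\begin{main}
The kernel of $f_*\colon\cE(X)\to\cE(Y)$ is finite, of order at most that of $D(f)$. In particular, if $D(f)=0$ and $Y$ satisfies $(\mathrm E')$, then $X$ satisfies $(\mathrm E')$.
\end{main}

Proposition 4.6 shows that $D(f)=0$, with no condition on $Y$, in each of the following cases:
\begin{itemize}
\item $X$ is the product of $Y$ and a rationally connected variety;
\item $f$ has a rational section;
\item $X$ is a Severi--Brauer scheme over $Y$;
\item $f$ is a quadric bundle whose fibers have rank at least $3$ in codimension one;
\item $f$ is a conic bundle with irreducible discriminant and reduced fibers in codimension one.
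\end{itemize}
It also gives bases of general type with $D(Y)=0$, over which $(\mathrm E')$ ascends along every $f$.

When $D(f)=0$ we also obtain a local-global principle which assumes nothing about the arithmetic of $Y$. A class in $\CH_0(Y)$ lifts to $\CH_0(X)$ if, and only if, it has an adelic lift orthogonal to $\Br X$. See Corollary 4.5.

The proof restricts $f$ to a curve $B$ and applies \cite{HW1}. The difficulty is that the rational equivalences given on $Y_{k_v}$ live on reducible curves which depend on $v$, while $B$ must be one smooth and sufficiently general curve over $k$. Proposition 3.4 shows that, modulo $n$, every rational equivalence over a local field can be realized on a smooth complete intersection in $Y\times\PP^r$. Such curves are parametrized by an affine space, where weak approximation and Hilbert's irreducibility theorem are available.

\begin{remark}
We do not prove ascent when $D(f)\neq0$, and our conclusion is $(\mathrm E')$ rather than (E). See Remarks 4.7.
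\end{remark}

\section{Preliminaries}

All cohomology is \'etale. We write $V_v$ for $V_{k_v}$ and $\kappa(v)$ for the residue field at a finite place $v$. If $Y^\circ\subset Y$ is open, we set $X^\circ=f^{-1}(Y^\circ)$. Zero-cycles on smooth varieties will be moved into dense open subsets without comment.

Let $Y^\circ$ be big, and take coefficients $\mu_n$ or $\Lambda$. By purity, $H^3(Y)\to H^3(Y^\circ)$ is injective. Its image is the common kernel of the residue maps to $H^0(k(Z),\Q/\Z(-1))$, where $Z$ runs over the components of $Y\setminus Y^\circ$ of codimension two. We regard $H^3(Y)$ as a subgroup of $H^3(Y^\circ)$.

\begin{lemma}
For every $n$ we have $R^1f_*\mu_n=0$.
\end{lemma}

\begin{proof}
Let $A$ be a strict local ring of $Y$, with field of fractions $K$, and consider a $\mu_n$-torsor over $X_A$. Smooth projective rationally connected varieties are simply connected, so on $X_K$ the torsor comes from some $a\in K^*$. The fiber over each height one prime of $A$ has a component of multiplicity one, by \cite{GHS} (see \cite{CT3}, Th\'eor\`eme 7.5). Hence $\dv a$ is divisible by $n$. Since $A$ is factorial and $A^*$ is divisible, $a$ is an $n$-th power. As $X_A$ is normal, the torsor is trivial.
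\end{proof}

It follows that $R^2f_*\mu_n$ is the $n$-torsion subsheaf of $R^2f_*\Lambda$. Further, for every open $Y^\circ$, the Leray spectral sequence gives an exact sequence
\begin{multline}\label{leray}
0\to H^2(Y^\circ,\Lambda)\to H^2(X^\circ,\Lambda)\to H^0(Y^\circ,R^2f_*\Lambda)\\
\overset{\delta}{\longrightarrow}H^3(Y^\circ,\Lambda)\to H^3(X^\circ,\Lambda).
\end{multline}
There is a similar sequence with coefficients $\mu_n$, whose connecting map we denote by $\delta_n$.

\begin{lemma}
After shrinking $U$, there is an integer $N\geq1$ with the following property. Let $B$ be a smooth, projective and geometrically connected $k$-curve, and let $B\to Y$ be a morphism whose image meets $U$. Assume that $W=X\times_YB$ is smooth, and let $g\colon W\to B$ be the projection. Then $N$ kills $\Br W/g^*\Br B$. It also kills the cokernel of $g_*\colon\CH_0(W_F)\to\Pic(B_F)$ for every field $F\supset k$.
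\end{lemma}

\begin{proof}
Decompose the diagonal of the generic fiber as in \cite{BS}, and spread out. We may then assume that $f$ is smooth over $U$ with rationally connected fibers, and that the fiber $V$ over any field-valued point of $U$ has a zero-cycle $z$ of degree $N$ which, over the function field of $V$, is rationally equivalent to $N$ times the generic point. This gives the second assertion.

Now let $V$ be the generic fiber of $g$ and let $\beta\in\Br W$. Then $N\beta=g^*\beta(z)$. The class $\beta(z)$ is a sum of corestrictions of Brauer classes of smooth projective curves which are finite over $B$. Hence it lies in $\Br B$.
\end{proof}

We fix $U$ and $N$ as in this proof. Recall that, on a smooth projective variety over $k_v$, the class modulo $n$ of an effective zero-cycle is a locally constant function of the cycle (\cite{W}, Lemme 1.8). So is the value of a Brauer class defined near its support. The next statement is a variant of Harari's formal lemma \cite{H}.

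\begin{lemma}
Let $\beta\in\Br f^{-1}(U)$ be a class which is not in $\Br X$, and let $n\geq 1$. Then there are a finite place $v$ and a zero-cycle $c$ on $f^{-1}(U)_v$ such that $\beta(c)\neq0$ and the class of $c$ lies in $n\CH_0(X_v)$.
\end{lemma}

\begin{proof}
By purity, $\beta$ has a nonzero residue $\rho$ along some prime divisor of $X$. By the theorems of Hilbert and Chebotarev, there are a finite extension $F$ of some nonarchimedean $k_v$ and a general $F$-point $x$ of this divisor such that $\rho(x)\neq0$ in $H^1(F,\Q/\Z)$. Choose a curve through $x$ which is transversal to the divisor and meets $f^{-1}(U)$, and let $s$ be a local parameter on it at $x$. Near $x$, the value of $\beta$ on this curve is a constant plus $\rho(x)\cup s$. It is therefore not constant on any punctured neighborhood of $x$. Take for $c$ the norm to $k_v$ of the difference of two suitable points close to $x$.
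\end{proof}

Let $\mathscr V$ be smooth and projective of relative dimension $d$ over the ring of integers of $k_v$, and let $n$ be prime to $v$. Saito and Sato (\cite{SS}, Theorem 0.6) proved that the cycle map
\begin{equation}\label{ss}
\CH_1(\mathscr V)/n\to H^{2d}(\mathscr V,\mu_n^{\otimes d})=H^{2d}(\mathscr V_{\kappa(v)},\mu_n^{\otimes d})
\end{equation}
is bijective. The special fiber has trivial normal bundle, so this map kills every curve contained in that fiber. Thus \emph{vertical curves vanish in $\CH_1(\mathscr V)/n$}. The following consequence is in the spirit of \cite{W}, \S2.

\begin{lemma}
For fixed $n$ and almost all $v$, the map $f_*\colon\CH_0(X_v)/n\to\CH_0(Y_v)/n$ is bijective.
\end{lemma}

\begin{proof}
By \eqref{ss} and Poincar\'e duality, this map is dual to the map $H^1(Y_{\kappa(v)},\Z/n)\to H^1(X_{\kappa(v)},\Z/n)$. The equalities $f_*\Z/n=\Z/n$ and $R^1f_*\Z/n=0$ spread out, by constructibility and proper base change. Hence the latter map is bijective for almost all $v$.
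\end{proof}

Finally, we recall the result of Harpaz and Wittenberg in the form that we need.

\begin{theorem}[\cite{HW1}, \S8.3.1]
Let $g\colon W\to B$ be a dominant morphism from a smooth, projective and geometrically integral $k$-variety to a smooth projective curve. Assume that its geometric generic fiber is rationally connected and that the fibers over almost all closed points satisfy $(\mathrm E)$. If $w\in\cA(W)$ is orthogonal to $\Br W$ and $g_*w$ comes from $\Pic B$, then the image of $w$ in $\widehat{\cA(W)}$ comes from $\widehat{\CH_0(W)}$.
\end{theorem}

Section 8.3.1 of \cite{HW1} belongs to the proof of Theorem 8.3 of that paper, where $B$ is assumed to satisfy (E). That assumption serves only to show that $g_*w$ comes from $\widehat{\Pic B}$, which here is part of the hypothesis.

\section{Rational equivalences and complete intersections}

In this section $F=k_v$ is a completion of $k$, we write $Y$ for $Y_F$, and $n\geq2$ is fixed. Curves need not be connected.

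A \emph{relation} on $Y$ is a triple $(C,\pi,t)$, where $C$ is a smooth projective curve, $\pi\colon C\to Y$ is a morphism and $t$ is a rational function which is nonzero on every component of $C$. Its \emph{boundary} is the zero-cycle $\pi_*\dv t$. A relation is a \emph{loop} if its boundary lies in $nZ_0(Y)$.

Let $F$ be nonarchimedean and let $\theta\in H^3(Y,\mu_n)$. Let $Z\subset Y$ be a finite set of closed points and let $j$ be the inclusion of its complement. Since $H^3(Z,\mu_n)=0$, the class $\theta$ lifts to some $\tilde\theta\in H^3(Y,j_!\mu_n)$. Let $\mathscr C\to P$ be a flat projective family of curves over an $F$-scheme, with a morphism $\pi\colon\mathscr C\to Y$. For $\tau\in H^1(\mathscr C\setminus\pi^{-1}Z,\mu_n)$, set
\begin{equation}\label{trace}
\langle\theta,\tau\rangle=\operatorname{Tr}(\pi^*\tilde\theta\cup\tau)\in H^2(P,\mu_n).
\end{equation}
Here $\operatorname{Tr}$ is the trace map of \cite{SGA4}, XVIII, 2.9, which commutes with base change.

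For a loop $(C,\pi,t)$, let $Z$ contain the images of the zeros and poles of $t$, and let $\tau$ be the Kummer class of $t$. We obtain a number $\langle\theta,t\rangle\in H^2(F,\mu_n)=\Z/n$. If $\tilde\theta$ is changed by the image of $\gamma\in H^2(Z,\mu_n)$, this number changes by $\pm\gamma(\pi_*\dv t)=0$. It is therefore independent of $\tilde\theta$ and of $Z$. It is additive in $t$, and components contracted by $\pi$ do not contribute to it.

\begin{lemma}
Assume that $v$ is prime to $n$ and that $\theta$ extends to a smooth projective model $\mathscr Y$ of $Y$. For every curve $\Gamma$ in the special fiber of $\mathscr Y$, there is a loop with $\langle\theta,t\rangle=\pm\,\theta\cdot\Gamma$.
\end{lemma}

\begin{proof}
By \eqref{ss}, $\Gamma$ is congruent modulo $nZ_1(\mathscr Y)$ to a sum of divisors of functions on integral two-dimensional subschemes of $\mathscr Y$. Let $\pi\colon\mathscr C\to\mathscr Y$ be the disjoint union of resolutions of the horizontal ones, and let $t$ be the resulting function on $\mathscr C$. Comparing horizontal parts shows that the generic fiber $(C,\pi,t)$ is a loop. Comparing vertical parts shows that, if $\Theta$ is the vertical part of $\dv_{\mathscr C}t$, then $\pi_*\Theta=\Gamma$ in $\CH_1(\mathscr Y_{\kappa(v)})/n$.

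The closure of $Z$ in $\mathscr Y$ has no cohomology in degree $3$, so $\tilde\theta$ can be chosen on $\mathscr Y$. The trace on $H^4(C,\mu_n^{\otimes2})$ factors through the boundary map to $H^5_{\mathscr C_{\kappa(v)}}(\mathscr C,\mu_n^{\otimes2})$. The boundary of the Kummer class of $t$ is the class of $\Theta$. Hence $\langle\theta,t\rangle=\pm\,\theta\cdot\pi_*\Theta=\pm\,\theta\cdot\Gamma$.
\end{proof}

A \emph{root} of a Cartier divisor $D$ is a line bundle $\mathcal N$ together with an isomorphism $\mathcal N^{\otimes n}\simeq\cO(D)$. It defines a $\mu_n$-torsor outside the support of $D$. Roots of the zero divisor are the same as $\mu_n$-torsors.

\begin{lemma}
Let $P$ be a smooth $F$-variety and let $p\in P(F)$. Let $\mathscr B\to P$ be a flat projective family of curves and let $\mathscr D$ be a difference of two relative effective Cartier divisors on $\mathscr B$.
\begin{enumerate}
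\item[(i)] Every root of $\mathscr D_p$ extends over an \'etale neighborhood of $p$ with trivial residue extension. In particular, it gives a root of $\mathscr D_{p'}$ for all $p'\in P(F)$ close to $p$.
\item[(ii)] A class in $H^2(P,\mu_n)$, such as \eqref{trace}, takes the same value at all $p'\in P(F)$ close to $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be the henselization of $P$ at $p$. By proper base change, $H^i(\mathscr B_A,\mu_n)=H^i(\mathscr B_p,\mu_n)$. The case $i=2$ shows that $\mathscr D_A$ has a root, and the case $i=1$ allows us to prescribe its special fiber. Also $H^2(A,\mu_n)=H^2(F,\mu_n)$. Now spread out and use the inverse function theorem.
\end{proof}

For a finite \'etale $F$-scheme $T$ with a morphism to $Y$, write $[T]$ for its push-forward in $Z_0(Y)$. A relation usually has zeros and poles whose images cancel in $Y$. The next lemma gives all of these multiplicity $n$.

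\begin{lemma}
Let $T_0$ and $T_\infty$ be finite \'etale $F$-schemes over $Y$, and suppose given a relation whose boundary is congruent to $[T_0]-[T_\infty]$ modulo $nZ_0(Y)$. Then there are a projective nodal curve $C$ over $Y$ and a finite morphism $t\colon C\to\PP^1$ such that
\[
t^{-1}(0)=T_0\sqcup E_0,\qquad t^{-1}(\infty)=T_\infty\sqcup E_\infty
\]
as schemes over $Y$. Here $E_0$ and $E_\infty$ are disjoint unions of schemes of the form $\Spec L[s]/(s^n)$, with $L/F$ finite.

If $F$ is nonarchimedean and $T_0=T_\infty=\emptyset$, the normalization of $C$ is a loop with the same numbers $\langle\theta,t\rangle$ as the given one.
\end{lemma}

\begin{proof}
We first make all zeros and poles simple. On a component of the given curve, write $\dv t$ as a nonempty sum $\sum_i\varepsilon_ia_i$ of closed points, with $\varepsilon_i=\pm1$ and repetitions allowed. Take a sufficiently ample divisor $H$. Choose reduced divisors $H_i\in|H|$ and $H_i'\in|H+\varepsilon_ia_i|$ which are disjoint from each other and from all the points $a_j$. The divisors $\varepsilon_ia_i+H_i-H_i'$ and $\sum_i(H_i'-H_i)$ are principal, have multiplicities $\pm1$, and add up to $\dv t$. Thus $t$ is a product of nonconstant functions with simple zeros and poles. Replace the component by one copy for each factor.

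Let $G$ be the free abelian group on the isomorphism classes of $Y$-schemes $\Spec L$, with $L/F$ finite. Consider the element
\[
\gamma=(\text{simple zeros})-(\text{simple poles})-T_0+T_\infty\in G.
\]
It lies in the kernel of $G\to Z_0(Y)/n$. This kernel is generated by the elements $\Spec L-[L:F(y)]\,y$ and $ny$, where $y$ is a closed point of $Y$ and $\Spec L$ lies over $y$. Each generator is the difference between the simple zeros and the simple poles of a function on the line $\PP^1_{F(y)}$, contracted to $y$. For the first, divide a polynomial defining $L$ by a coprime product of $[L:F(y)]$ distinct linear factors. For the second, divide a product of $n$ distinct linear factors, none vanishing at $0$, by $s^n$.

By adding such lines, with these functions or their inverses, we arrange that $\gamma=0$. All zeros and poles now have order $1$ or $n$. Let $T$ be the scheme of simple zeros. After adding $T_0\times\PP^1$ with its coordinate function, the simple zeros form $T_0\sqcup T$ and the simple poles form $T_\infty\sqcup T$.

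Finally, attach $T\times\PP^1$ by identifying $T\times\{0\}$ with the copy of $T$ among the zeros and $T\times\{\infty\}$ with the copy among the poles. Map it to $Y$ through $T$, and extend $t$ to it by $s^{n-1}$. At a node above $0$ or $\infty$, the fiber of $t$ is the spectrum of
\[
L[[x,s]]/(xs,\,x+s^{n-1})=L[s]/(s^n).
\]
The last assertion holds because we have only factored $t$ and added contracted components.
\end{proof}

Let $C_1,\dots,C_h$ be curves given by the lemma, with schemes $T_{j,0}$ and $T_{j,\infty}$. Let $C$ be their disjoint union, with its function $t$, and let $T$ be the disjoint union of all the $T_{j,0}$ and $T_{j,\infty}$. Let $r\geq3$ be a multiple of $n$. Put $Y'=Y\times\PP^r$ and $e=\dim Y'$, and fix a very ample sheaf $\cO(1)$ on $Y'$. A curve in $Y'$ is \emph{of type $(a,b)$} if it is cut out by $e-2$ sections of $\cO(a)$ and one section of $\cO(b)$.

\begin{proposition}
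Let $\Sigma\subset T$ be a subscheme, with a given embedding in $\PP^r$. Let $a$ be a sufficiently large multiple of $n$, and let $b$ be a multiple of $n$ which is sufficiently large in terms of $a$. Then there are an embedding of $T$ in $Y'$ over $Y$, extending that of $\Sigma$, and a smooth curve $B\supset T$ of type $(a,b)$ with the following properties.
\begin{enumerate}
\item[(i)] For every $j$, the class of $T_{j,0}-T_{j,\infty}$ lies in $n\Pic B$.
\item[(ii)] If $F$ is nonarchimedean and $T_{j,0}=T_{j,\infty}=\emptyset$, there is a class $\tau_j\in H^1(B,\mu_n)$ such that $\langle\theta,\tau_j\rangle=\langle\theta,t|_{C_j}\rangle$ for all $\theta\in H^3(Y,\mu_n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We link $C$ to a curve $R$ in such a way that $t$ is an $n$-th power on $C\cap R$, and then smooth $C\cup R$.

\emph{The embedding.} Choose a sufficiently ample line bundle $\mathcal L$ on $C$ which is congruent to $\pi^*\omega_Y\otimes\omega_C^{-1}$ modulo $n\Pic C$. Since $r\geq3$, a general $(r+1)$-tuple of sections of $\mathcal L$ with the prescribed values on $\Sigma$ embeds the nodal curve $C$ in $\PP^r$. This embeds $C$ in $Y'$. Its conormal sheaf $\mathcal I/\mathcal I^2$ is locally free of rank $e-1$. Since $n$ divides $r$,
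\[
\det(\mathcal I/\mathcal I^2)=\pi^*\omega_Y\otimes\mathcal L^{-r-1}\otimes\omega_C^{-1}\in n\Pic C.
\]

\emph{The first $e-2$ equations.} Let $\mathcal I(a)$ be globally generated, and take $e-2$ general sections of it. Their images in $(\mathcal I/\mathcal I^2)(a)$ are independent at every point of $C$, because dependence is a condition of codimension two. They cut out a Cohen--Macaulay scheme $V$ of pure dimension two, on which $C$ is a Cartier divisor. We have
\[
\cO_V(-C)|_C=\det(\mathcal I/\mathcal I^2)\otimes\cO_C((e-2)a)=\mathcal M_0^{\otimes n}
\]
for some line bundle $\mathcal M_0$. Put $\mathcal M=\mathcal M_0(b/n)$, so that $\cO_V(b)(-C)|_C=\mathcal M^{\otimes n}$.

\emph{The last equation.} Put $E=t^{-1}(0)\sqcup t^{-1}(\infty)$. For large $b$, choose a section $\sigma_1$ of $\mathcal M$ which vanishes on the scheme $t^{-1}(\infty)$ and has finitely many zeros. Then choose a section $\sigma_0$ which vanishes neither at those zeros nor at any point of $t^{-1}(0)$. The section
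\[
\sigma=\sigma_0^n-t\,\sigma_1^n
\]
of $\mathcal M^{\otimes n}$ is regular and has no zero on $E$. Every component of $C$ meets $E$, so the zero scheme of $\sigma$ is finite. On this scheme $u=\sigma_0/\sigma_1$ is a unit and $t=u^n$.

For large $b$, the sheaf $\cO_V(b)(-2C)$ is globally generated and has no $H^1$. So $\sigma$ lifts to a section of $\cO_V(b)(-C)$ which vanishes identically on no component of $V$. Let $R$ be its divisor. Sections of $\cO_V(b)$ lift to $Y'$ for large $b$, so $B_0=C+R$ is a curve of type $(a,b)$. It coincides with $C$ near $E$, and $C\cap R$ is the zero scheme of $\sigma$.

\emph{The roots.} Let $D_j$ be the divisor of $t|_{C_j}$, viewed as a Cartier divisor on $B_0$. The curve $B_0$ is obtained by gluing $C$ and $R$ along $C\cap R$. Glue their trivial line bundles by the unit which is $u$ on $C_j\cap R$ and $1$ elsewhere. The $n$-th power of the resulting bundle has a rational section equal to $t$ on $C_j$, and to $1$ on $R$ and on the other $C_i$. The divisor of this section is $D_j$, so we have constructed a root of $D_j$. The associated $\mu_n$-torsor is the Kummer class of $t$ on $C_j$, and is trivial on all other components of $B_0$.

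\emph{Smoothing.} Let $P_E$ be the affine space of all systems of equations of type $(a,b)$ which vanish on $E$. The scheme $E$ has embedding dimension at most one at each point. Hence, for large $a$ and $b$, a general member of $P_E$ is a curve which is smooth along $E$. By Bertini's theorem it is smooth everywhere (cf. \cite{AK}).

Near the point $p_0$ defining $B_0$, the universal family is flat. The constant subschemes given by the connected components of $E$ are relative Cartier divisors there, since they are flat and are Cartier on $B_0$. Every neighborhood of $p_0$ in $P_E(F)$ is Zariski dense. By Lemma 3.2(i), our roots therefore deform to roots of the divisors $D_j$ on a smooth member $B$.

On $B$, a subscheme $\Spec L[s]/(s^n)$ is $n$ times a closed point. Thus $D_j$ is congruent to $T_{j,0}-T_{j,\infty}$ modulo $n$, which proves (i). In case (ii), $D_j$ is divisible by $n$, so the associated torsor extends to a class $\tau_j\in H^1(B,\mu_n)$. Now apply Lemma 3.2(ii) to \eqref{trace}, for each element $\theta$ of the finite group $H^3(Y,\mu_n)$. If $B$ is close enough to $B_0$, then $\langle\theta,\tau_j\rangle$ can be computed on $B_0$, where it equals $\langle\theta,t|_{C_j}\rangle$.
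\end{proof}

\section{Proof of the main theorem}

We return to the number field $k$. Put $\mathscr F=R^2f_*\mu_N$. Choose a big open set $Y^\circ\supset U$ such that $\Delta=Y^\circ\setminus U$ is a smooth divisor on which $\mathscr F$ is locally constant. Consider the finite group
\[
\Phi=H^0(Y^\circ,\mathscr F)\subset H^0(Y^\circ,R^2f_*\Lambda).
\]
By \eqref{leray}, $\delta(\Phi)\cap D(Y)$ is a subgroup of $D(f)$. Let $q$ be its order. For each $\varphi\in\Phi$ with $\delta\varphi=0$, choose a lift of $\varphi$ to $H^2(X^\circ,\Lambda)$. Let $\fB\subset\Br X^\circ$ be the finite group generated by the images of these lifts.

Let $r\geq 3$, let $\Sigma\subset U\times\PP^r$ be a finite reduced subscheme, and let $a$ and $b$ be large. Let $P$ be the affine space of all systems of equations of type $(a,b)$ on $Y\times\PP^r$ which vanish on $\Sigma$. For $p\in P(k)$, write $B$ for the corresponding subscheme and $g\colon W=X\times_YB\to B$ for the projection.

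\begin{lemma}
For all $p$ in a Hilbert subset of $P(k)$, the following hold.
\begin{enumerate}
\item[(i)] $B$ is a curve whose image lies in $Y^\circ$ and meets $U$. Both $B$ and $W$ are smooth and geometrically connected.
\item[(ii)] The restriction map $\Phi\to H^0(B,R^2g_*\mu_N)$ is bijective.
\item[(iii)] If $\varphi\in\Phi$ and $\delta\varphi\notin H^3(Y,\Lambda)$, then $\delta\varphi$ has nonzero image in $H^3(B,\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equations have no base points outside $\Sigma$, and $f$ is smooth over $U$. Bertini's theorems, applied on $Y\times\PP^r$ and on $X\times\PP^r$, give (i) for general $p$. They also show that the inverse image of $\Delta$ in $B$ is reduced.

Let $i$ and $j$ be the inclusions of $\Delta$ and $U$ in $Y^\circ$. Then $\Phi$ is the fiber product of $H^0(U,j^*\mathscr F)$ and $H^0(\Delta,i^*\mathscr F)$ over $H^0(\Delta,i^*j_*j^*\mathscr F)$. By Abhyankar's lemma, $i^*j_*j^*\mathscr F$ is locally constant and its formation commutes with pull-back to a transversal curve. Choose connected Galois covers of $U$ and of each component of $\Delta$ which trivialize these three sheaves. By proper base change, (ii) holds as soon as the pull-backs of these covers to $B$ are connected.

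Let $Z$ be one of the covers. Away from $\Sigma$, its pull-back to the universal curve is a vector bundle over an open subset of $Z\times\PP^r$. It is therefore irreducible, and it dominates $P$. Hilbert's irreducibility theorem gives (ii).

Let $\theta=\delta\varphi$ be as in (iii). It has a nonzero residue along a component $Z$ of $Y\setminus Y^\circ$ of codimension two. Let $P^\circ\subset P$ be the open set of smooth curves which lie over $Y^\circ$. The trace of $\theta$ along the universal curve is a class $\chi\in H^1(P^\circ,\Q/\Z)$. Away from $\Sigma$, the universal curve is smooth over $Y$, so the pull-back of $\theta$ has a nonzero residue along the inverse image $\mathscr Z$ of $Z$.

A general curve through a point of $Z\times\PP^r$ is smooth and meets $(Y\setminus Y^\circ)\times\PP^r$ only at that point. Hence $\mathscr Z$ maps birationally onto a divisor of $P$. Residues commute with proper push-forward, so $\chi$ has a nonzero residue along this divisor. Thus $\chi\neq0$, and $\chi(p)\neq0$ for all $p$ in a Hilbert set. Since $\chi(p)$ is the trace of $\theta|_B$, this proves (iii).
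\end{proof}

\begin{proposition}
Let $m\geq2$ be a multiple of $N$ which kills $\fB$, and put $n=mN$. Let finitely many classes $z^j\in\cA(X)$ and $y^j\in\CH_0(Y)$ be given. Assume that $z^j$ is orthogonal to $\fB\cap\Br X$ and that $f_*z^j=y^j$ in $\cA(Y)/n$. Then there is a curve $B$ as in Lemma 4.1 with the following properties.
\begin{enumerate}
\item[(i)] For each $j$ there is a class $w^j\in\cA(W)$ which is orthogonal to $\fB$ and maps to $z^j$ in $\cA(X)/m$. Further, $g_*w^j$ is the image of a class $y^j_B\in\Pic B$ which maps to $y^j$.
\item[(ii)] If $\varphi\in\Phi$ and $\delta\varphi\in H^3(Y,\Lambda)\setminus D(Y)$, there are a finite place $v$ and a class $\tau\in H^1(B_v,\mu_n)$ such that $\langle\delta_n\varphi,\tau\rangle\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $y^j=[y^j_+]-[y^j_-]$, where $y^j_\pm$ are finite \'etale $k$-schemes over $U$. Let $\Sigma$ be the disjoint union of all of these schemes. Embed it in $\PP^r$, and hence in $U\times\PP^r$, where $r\geq3$ is a multiple of $n$.

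Represent the components of $z^j$ by cycles $z^j_v$ lying over $U$. After changing them by norms at the archimedean places, we have
\begin{equation}\label{cong}
f_*z^j_v-y^j\in n\CH_0(Y_v)\quad\text{for all }v.
\end{equation}

Let $S$ be a sufficiently large finite set of places, containing the archimedean ones. For $v\notin S$, the fibers of $f$ over the points of $\Sigma_v$ have rational points, and $\fB$ vanishes at these points. Replace $z^j_v$ by the lift of $y^j_+-y^j_-$ made from such points. By Lemma 2.4, this does not change its class modulo $n$.

The family $(z^j_v)$ now defines a character of $\fB$, which is trivial on $\fB\cap\Br X$. By Lemma 2.3, the characters of $\fB$ given by local cycles whose classes are divisible by $n$ have common kernel $\fB\cap\Br X$. They therefore generate the dual of $\fB/(\fB\cap\Br X)$. Adding finitely many such cycles and enlarging $S$, we make each family $(z^j_v)$ orthogonal to $\fB$. Condition \eqref{cong} is preserved.

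Let $\varphi$ be as in (ii). The residues of $\delta_n\varphi$ are those of $\delta\varphi$, so $\delta_n\varphi$ lies in $H^3(Y,\mu_n)$. For infinitely many $v$ there is a curve $\Gamma$ in the reduction with $\delta_n\varphi\cdot\Gamma\neq0$. Lemma 3.1 gives a loop at one of these places which pairs nontrivially with $\delta_n\varphi$. Choose such a loop for each $\varphi$, and add its place to $S$.

Let $v\in S$. Write $z^j_v$ as the difference of the images of two finite \'etale $k_v$-schemes $z^j_{v,\pm}$ over $f^{-1}(U)_v$, and put
\[
T_{j,0}=z^j_{v,+}\sqcup(y^j_-)_v,\qquad T_{j,\infty}=z^j_{v,-}\sqcup(y^j_+)_v.
\]
By \eqref{cong}, Lemma 3.3 applies to each of these pairs. Apply it also to the chosen loops at $v$. Then apply Proposition 3.4, with the same $a$ and $b$ for all $v\in S$. We obtain points $p_v\in P(k_v)$ which define smooth curves. On the curve at $v$, the divisors $T_{j,0}-T_{j,\infty}$ have roots, and there are classes $\tau$ as required in (ii) for the loops chosen at $v$.

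The schemes $z^j_{v,\pm}$ map to the pull-back of $X$ to this curve. At their images, the pull-back of $X$ to the universal curve is smooth over $P$. These maps therefore extend over an \'etale neighborhood of $p_v$, while $\Sigma$ stays fixed. By Lemma 3.2, the roots and the classes $\tau$ persist for all $p$ close to $p_v$, with unchanged pairings. The deformed cycles have the same class in $\CH_0(X_v)/m$ as $z^j_v$, and the same pairing with $\fB$.

A Hilbert subset of $P(k)$ is dense in $\prod_{v\in S}P(k_v)$ by \cite{Ek}. Choose $p$ in the set of Lemma 4.1 and close to all the $p_v$. Then (ii) holds. Let $y^j_B$ be the class of $y^j_+-y^j_-$ on $B$. For $v\in S$ we have obtained cycles $w^j_v$ on $W_v$ with
\[
g_*w^j_v-y^j_B\in n\Pic B_v\subset m\,g_*\CH_0(W_v),
\]
where the inclusion comes from Lemma 2.2. Changing $w^j_v$ by $m$ times a cycle, we get $g_*w^j_v=y^j_B$. For $v\notin S$, the cycle $z^j_v$ comes from points of the fibers of $g$ over $\Sigma$, and this defines $w^j_v$. The classes $w^j=(w^j_v)$ satisfy (i).
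\end{proof}

Let $B$ be as in the proposition. Let $Q\subset\Br W$ be the subgroup generated by $g^*\Br B$ and the image of $\fB$. Put
\[
\mathcal K=\{c\in m\cA(W)\colon g_*c=0\},
\]
and let $Q'\supset Q$ be the annihilator of $\mathcal K$ in $\Br W$.

\begin{lemma}
The group $\Br W/Q$ is finite, and $[Q':Q]\leq q$.
\end{lemma}

\begin{proof}
We use the sequence \eqref{leray} for $g$. Let $G$ be the group of those $\beta\in H^2(W,\Lambda)$ such that $N\beta\in g^*H^2(B,\Lambda)$. The kernel $\Pic W\otimes\Q/\Z$ of the surjection $H^2(W,\Lambda)\to\Br W$ is divisible. Hence Lemma 2.2 shows that $G\to\Br W$ is surjective.

By Lemma 4.1(ii), each $\beta\in G$ determines an element $\varphi(\beta)\in\Phi$. If $\delta\varphi(\beta)=0$, then $\beta$ differs from the restriction of the chosen lift of $\varphi(\beta)$ by an element of $g^*H^2(B,\Lambda)$. Its Brauer class then lies in $Q$. This proves the first assertion. For the second, it suffices to show that $\delta\varphi(\beta)\in D(Y)$ whenever the Brauer class of $\beta$ lies in $Q'$.

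Let $\beta$ be such an element and put $\varphi=\varphi(\beta)$. The class $\delta\varphi$ vanishes on $B$, because $\varphi|_B$ lifts to $\beta$. By Lemma 4.1(iii), it lies in $H^3(Y,\Lambda)$. Suppose that it is not in $D(Y)$, and take $v$ and $\tau$ as in Proposition 4.2(ii).

Let $d\in\Pic B_v$ be the $n$-torsion class defined by $\tau$. Choose $u\in\CH_0(W_v)$ with $g_*u=Nd$. Then $c=mu$, placed at $v$, belongs to $\mathcal K$. Write $m\beta=g^*\alpha$, so that $n\beta=g^*(N\alpha)$. Let $\partial\colon H^2(B,\Lambda)\to H^3(B,\mu_n)$ be the Bockstein map for multiplication by $n$. The connecting maps for multiplication by $n$ and for $g^*$ anticommute, whence $\partial(N\alpha)=\pm\,\delta_n\varphi|_B$. Further, the Bockstein of $\tau$ in $H^2(B_v,\widehat\Z(1))$ is the Chern class of $d$. The two Bockstein maps are adjoint, up to sign, for the cup product. Therefore
\[
\beta(c)=(N\alpha)(d)=\pm\langle\partial(N\alpha),\tau\rangle=\pm\langle\delta_n\varphi,\tau\rangle\neq0.
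\]
This contradicts the definition of $Q'$.
\end{proof}

\begin{theorem}
The kernel of $f_*\colon\cE(X)\to\cE(Y)$ is finite, of order at most that of $D(f)$. In particular, if $D(f)=0$ and $Y$ satisfies $(\mathrm E')$, then $X$ satisfies $(\mathrm E')$.
\end{theorem}

\begin{proof}
We show that the kernel has at most $q$ elements. Suppose that $\hat z^0,\dots,\hat z^q\in\widehat{\cA(X)}$ represent distinct elements of it. Choose $m$ as in Proposition 4.2 so that no difference $\hat z^i-\hat z^j$ with $i\neq j$ comes from $\CH_0(X)$ modulo $m$. Let $z^j\in\cA(X)$ represent $\hat z^j$ modulo $n=mN$. Then $z^j$ is orthogonal to $\fB\cap\Br X$, and $f_*z^j$ is congruent modulo $n$ to a global class $y^j$. Take $B$ and $w^0,\dots,w^q$ as in the proposition.

Each $w^j$ is orthogonal to $\fB$, and also to $g^*\Br B$ by the reciprocity law. Hence it defines a character of $\Br W/Q$. By Lemma 4.3, two of these characters, say those of $w^i$ and $w^j$, agree on $Q'$. By duality for finite abelian groups, every character of $\Br W/Q'$ is given by an element of $\mathcal K$. So there is a class $c\in\mathcal K$ such that $w=w^i-w^j-c$ is orthogonal to $\Br W$.

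We have $g_*w=y^i_B-y^j_B$, and almost all closed fibers of $g$ satisfy (E) by hypothesis (F). By Theorem 2.5, $w$ is congruent modulo $m$ to an element of $\CH_0(W)$. Pushing forward to $X$, we find that $\hat z^i-\hat z^j$ comes from $\CH_0(X)$ modulo $m$. This is a contradiction.
\end{proof}

\begin{corollary}
Assume that $D(f)=0$. A class $y\in\CH_0(Y)$ lies in $f_*\CH_0(X)$ if, and only if, its image in $\cA(Y)$ equals $f_*z$ for some $z\in\cA(X)$ orthogonal to $\Br X$.
\end{corollary}

\begin{proof}
The condition is necessary by the reciprocity law. Conversely, apply Proposition 4.2 to $z$ and $y$. Since $q=1$, we have $Q'=Q$. As above, we obtain a class $w\in\cA(W)$ orthogonal to $\Br W$ with $g_*w=y_B$. By Theorem 2.5, it comes from $\widehat{\CH_0(W)}$. The map $\widehat{\Pic B}\to\widehat{\cA(B)}$ is injective (\cite{W}, Remarques 1.1(v)). Hence $y_B\in g_*\CH_0(W)+N\Pic B$, and this group equals $g_*\CH_0(W)$ by Lemma 2.2.
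\end{proof}

It remains to show that $D(f)$ vanishes in the cases announced in the Introduction. Let $K=k(Y)$ and let $\overline X_K$ be the geometric generic fiber of $f$. Recall that a fiber is \emph{split} if it contains a geometrically integral open subset.

\begin{proposition}
We have $D(f)=0$ in each of the following cases.
\begin{enumerate}
\item[(a)] The generic fiber $X_K$ has a zero-cycle of degree one.
\item[(b)] $X=Y\times V$ and $f$ is the projection.
\item[(c)] $H^1(K,\Pic\overline X_K)=0$, $\Br\overline X_K=0$, and the fibers over all points of codimension one are split.
\item[(d)] The fibers over the points of codimension one are geometrically reduced conics, and at most one of them is singular.
\item[(e)] $Y$ is a projective space, or a complete intersection of dimension at least $4$ which contains a line defined over $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
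Let $\theta\in D(f)$. It suffices to show that $\theta$ vanishes on some big open set.

(a) A closed point of $X_K$ of degree $d$ extends to a finite flat cover of degree $d$ of a big open set, with a $Y$-morphism to $X$. The trace map then gives $d\theta=0$. These degrees have no common factor.

(b) For big $Y^\circ$ we have $H^0(Y^\circ,R^2f_*\Lambda)=H^0(k,H^2(V_{\overline k},\Lambda))$. By functoriality, $\delta$ factors through $H^3(k,\Lambda)=H^3(k,\mathbb G_m)=0$. Now apply \eqref{leray}.

(c) The hypotheses on $\overline X_K$ show that $\Pic X_K\otimes\Q/\Z$ maps onto $H^0(K,H^2(\overline X_K,\Lambda))$. By \eqref{leray} at the generic point, $\Br K\to\Br X_K$ is surjective and $H^3(K,\Lambda)\to H^3(X_K,\Lambda)$ is injective. Thus $\theta$ vanishes generically. Choose a big open set $Y^\circ$ such that $\theta$ vanishes on $X^\circ$ and $\theta|_{Y^\circ}$ is the Gysin image of a class $\rho\in H^1(Z,\Q/\Z)$, where $Z\subset Y^\circ$ is a smooth divisor.

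By the localization sequence on $X^\circ$, the pull-back of $\rho$ is the boundary of a class in $H^2(X^\circ\setminus f^{-1}Z,\Lambda)$. The Brauer class of the latter is $f^*\alpha$ for some $\alpha\in\Br K$. Let $y$ be a point of codimension one of $Y$, and put $\rho_y=0$ if $y\notin Z$. Then $\rho_y-\operatorname{res}_y\alpha$ vanishes in the function field of every component of $X_y$ of multiplicity one. Since $X_y$ is split, $\rho_y=\operatorname{res}_y\alpha$. Hence $\rho$ is the residue of a class in $\Br(Y^\circ\setminus Z)$, and its Gysin image is zero.

(d) Argue as in (c). At the only point $y$ where the fiber may fail to be split, $\rho_y-\operatorname{res}_y\alpha$ is either zero or the quadratic character which separates the two lines. This character is the residue at $y$ of the quaternion class of $X_K$, and that class has no other residue. Add it to $\alpha$ if necessary.

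(e) Here $H^1(Y_{\overline k},\Lambda)=H^3(Y_{\overline k},\Lambda)=0$, and $H^2(Y_{\overline k},\Lambda)=(\Q/\Z)h$, where $h$ is the hyperplane class. Since $H^3(k,\Lambda)=0$, we have $\theta=\chi\cup h$ for some $\chi\in H^1(k,\Q/\Z)$. Pairing with the reductions of the line shows that $\chi$ vanishes at almost all Frobenius elements. Thus $\chi=0$, and in fact $D(Y)=0$.
\end{proof}

\begin{remarks}
(a) Suppose that almost all reductions of $Y$ satisfy the integral Tate conjecture for one-cycles over their finite fields of definition, away from the characteristic. For a surface this amounts to the usual Tate conjecture. Poincar\'e duality then identifies $D(Y)$ with the group of classes in $H^3(Y,\Lambda)$ which vanish on almost all reductions. So $D(f)$ lies in a group of Tate--Shafarevich type which depends only on $Y$. We do not know how to deduce $(\mathrm E')$ for $X$ from $(\mathrm E')$ for $Y$ when $D(f)\neq0$.

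(b) The curve $B$ depends on the modulus $m$. The proof thus gives a global cycle for each $m$, but it does not make these cycles compatible in $\varprojlim\CH_0(X)/m$. This is why the theorem is stated for $(\mathrm E')$.
\end{remarks}

\end{document}
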